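\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,esint,cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\mathbf x}
\newcommand{\ba}{\mathbf a}
\newcommand{\m}{\mathbf m}
\newcommand{\qc}{q_{\rm cr}}
\newcommand{\qv}{q_{\rm cav}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\dist}{dist}

\title[Transonic flow with axial symmetry]
{Global Entropy Solutions to Multi-Dimensional Transonic Potential Flow with Axial Symmetry}
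\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study steady potential flow of a polytropic gas with $1<\gamma<2$ past a body of revolution in $\R^N$, $N\ge3$. The problem reduces to a planar system of mixed type with a geometric source that is singular on the axis. We prove two theorems. The first gives a global entropy solution, the axis included, for every body and every subsonic free stream, with no hypothesis on stagnation, cavitation or the flow angle. The second shows that this solution is smooth and subsonic outside a bounded set, and that its velocity tends to the free stream at the rate $|\x|^{-N}$. The proofs rest on a viscous approximation whose potential obeys a one-sided maximum principle against all control functions with gradient below a fixed subsonic level. Convergence follows from compensated compactness.
\end{abstract}
\maketitle

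\section{Introduction}

Steady irrotational flow of a polytropic gas is described by
\begin{equation}\label{pf}
\Dv(\rho u)=0,\qquad u=\nabla\phi,\qquad
\rho=\rho(q)=\Big(1-\frac{\gamma-1}{2}q^2\Big)^{\frac1{\gamma-1}},\quad q=|u|,
\end{equation}
where $\Dv$ is the divergence in $\R^N$. The pressure is $p=\rho^\gamma/\gamma$ and the Mach number is $M=q\rho^{(1-\gamma)/2}$. The equation is elliptic for $q<\qc=\sqrt{2/(\gamma+1)}$ and hyperbolic for $\qc<q<\qv=\sqrt{2/(\gamma-1)}$. The extreme states $q=0$ and $q=\qv$ are called stagnation and cavitation.

Write $\x=(x,\x')\in\R\times\R^{N-1}$ and $y=|\x'|$. A \emph{body of revolution} is a compact set $\mathcal O$, invariant under rotations about the $x$-axis, whose complement $\Omega$ is connected. The flow problem is to solve \eqref{pf} in $\Omega$ with
\begin{equation}\label{bc}
\rho u\cdot n=0\ \text{ on }\partial\Omega,\qquad
u\to u_\infty=(q_\infty,0,\dots,0)\ \text{ as }|\x|\to\infty .
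\end{equation}
We look for axisymmetric solutions $\phi=\phi(x,y)$. In the meridian domain $\Omega^+\subset\{y>0\}$ we write $u=(u_1,u_2)=q(\cos\theta,\sin\theta)$ and $u^\perp=(-u_2,u_1)$. With $\dv$ the planar divergence, \eqref{pf} becomes
\begin{equation}\label{mer}
\dv u^\perp=0,\qquad \dv(\rho u)=-\frac{N-2}{y}\,\rho u_2 .
\end{equation}
Flow past a sphere is the basic example.

The subsonic theory is classical. Shiffman \cite{Sh} and Bers \cite{Be} treated the plane, and Finn and Gilbarg \cite{FG} and Dong and Ou \cite{DO} treated higher dimensions. Past a smooth body there is a subsonic flow as long as $q_\infty$ is below a critical value, at which sonic speed is reached. Chen, Dafermos, Slemrod and Wang \cite{CDSW} obtained a sonic-subsonic flow at the critical value in the plane, and Huang, Wang and Wang \cite{HWW} did so in all dimensions. For axisymmetric flows, see also Xie and Xin \cite{XX} on subsonic and subsonic-sonic flows in nozzles, and the recent work of Wang, Wang and Wang \cite{WWW} on subsonic flows with large vorticity past an obstacle.

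Above the critical value shocks are expected \cite{M56}. Morawetz \cite{M85,M95} proposed to construct planar weak solutions by vanishing viscosity and compensated compactness. She proved convergence on the assumption that the approximate solutions avoid stagnation and cavitation and have bounded flow angle. Gamba and Morawetz \cite{GM} solved a viscous problem for this purpose. Chen, Slemrod and Wang \cite{CSW} removed the assumption on cavitation for $\gamma<3$. Chen, Giron and Schulz \cite{CGS} gave an unconditional existence theorem for planar flows with $\gamma=3$ that are supersonic everywhere, with an inequality in place of the slip condition. Feistauer and Ne\v cas \cite{FN} developed a different approach, based on a priori constraints on the potential. We refer to \cite{Ch} for a survey. For $N\ge3$ we know of no existence theorem for \eqref{pf}--\eqref{bc} past a prescribed body beyond the critical value, even for the sphere.

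Here we solve this problem for bodies of revolution. Our approach resembles the method of Huang, Li and Yuan \cite{HLY} for unsteady spherically symmetric flow. They fit the artificial viscosity to explicit control functions, so that a maximum principle gives bounds independent of the viscosity and of the size of the domain. Compensated compactness is then needed only away from the singularity of the source. Their control functions bound the Riemann invariants, which are not real in the elliptic region of \eqref{mer}. We apply control functions to the potential instead.

Let $f(q)$ be a primitive of $1/(\rho q)$. The field $f\rho u$ extends continuously to $|u|\le\qv$.

\begin{Definition}\label{def}
A locally Lipschitz axisymmetric function $\phi$ on $\Omega$ with $|\nabla\phi|\le\qv$ is a \emph{global entropy solution} if the following hold.

(i) $\int_\Omega\rho u\cdot\nabla\Phi\,d\x=0$ for every $\Phi\in W^{1,\infty}(\Omega)$ with bounded support.

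(ii) On every open subset of $\Omega^+$ where $u$ takes its values in a closed sector with vertex $0$ and opening less than $\pi$,
\begin{equation}\label{ent}
\dv\big(\theta u^\perp+f\rho u-u\big)+\frac{N-2}{y}f\rho u_2\ge0
\end{equation}
in distributions, $\theta$ being a continuous branch of the angle on the sector.

(iii) At every approximate jump point of $u$ in $\Omega^+$ with nonzero normal mass flux, the density is larger on the downstream side.
\end{Definition}

Condition (i) contains the equation across the axis and the slip condition. Inequality \eqref{ent} is the axisymmetric form of the entropy inequality of Osher, Hafez and Whitlow \cite{OHW}; see also \cite{CSW,CGS}. The sector removes the ambiguity of $\theta$. By \eqref{mer}, additive constants in $\theta$ and $f$ do not matter.

\begin{theorem}[Existence]\label{thm1}
Let $N\ge3$, $1<\gamma<2$ and $0<q_\infty<\qc$, and let $\mathcal O$ be any body of revolution. There is a global entropy solution such that, for some constants $C$ and $s_0$,
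\begin{equation}\label{control}
-Cs^{-1/2}\le\min_{|\x|=s}(\phi-q_\infty x)\le C\qquad\text{for all }s\ge s_0 .
\end{equation}
Moreover, $\dv(\rho u\otimes u+pI)$ is a locally finite measure in $\Omega^+$.
\end{theorem}

The construction depends on a number $q_1\in(q_\infty,\qc)$, which may be chosen freely.

\begin{theorem}[Regularity and far field]\label{thm2}
The solution constructed in Theorem \ref{thm1} is smooth near every Lebesgue point of $u$ in $\Omega$ at which $|u|<q_1$, points of the axis included. Outside a large ball it is smooth and subsonic, and
\begin{equation}\label{decay}
|u(\x)-u_\infty|\le C|\x|^{-N}.
\end{equation}
In particular, it solves \eqref{pf}--\eqref{bc}.
\end{theorem}

\begin{remark}
No relation between $q_\infty$ and the critical value is assumed. Whenever the problem has no solution with $q\le\qc$, our solution is supersonic on a bounded set of positive measure. The body may have tips, edges and ring-shaped components.
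\end{remark}

\begin{remark}
The range of $\gamma$ contains the physical range $1<\gamma\le5/3$. We do not prove uniqueness, and we do not exclude cavitation in the bounded supersonic set.
\end{remark}

The proof has three ingredients. First, we write $\rho u=T(q)\ba(u)$, where $\ba$ is uniformly elliptic and $T=1$ for $q\le q_1$, and we let only the factor $T$ lag along streamlines. This is a continuous analogue of the flux biasing in the schemes of \cite{EO,OHW}; a lag of the whole density was used in \cite{GM}. Our choice makes $\phi$ a supersolution of $\Dv\ba(\nabla\phi)=0$ wherever $q\le q_1$. One control function then gives \eqref{control}, and a family of control functions gives the gradient estimate behind Theorem \ref{thm2}. These arguments take place in $\R^N$ and do not see the axis. Second, the term of \eqref{ent} containing $\theta$ measures the curvature of the level lines of $\phi$. The theorem of turning tangents controls it, which gives a local dissipation estimate without any bound on $\theta$. Third, we prove a compactness lemma that allows stagnation, cavitation and unbounded angles.

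Section \ref{s2} collects the tools and introduces the approximate problem. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{s3} and \ref{s4}. The compactness lemma is proved in the Appendix.

\section{Preliminaries and Formulations}\label{s2}

Put $e=e(\theta)=(\cos\theta,\sin\theta)$ and $a\times b=a_1b_2-a_2b_1$. Chaplygin's variable and coefficient are
\[
\mu=\int_{\qc}^q\frac{\rho\,dq}{q}\in(-\infty,\mu_*],\qquad K(\mu)=\frac{1-M^2}{\rho^2}.
\]
One computes
\begin{equation}\label{K}
\frac{dK}{dq}=-\frac{(\gamma+1)M^4}{\rho^2q},\qquad
\frac{d}{d\mu}\frac1\rho=\frac{M^2}{\rho^2}.
\end{equation}
Thus $K'<0$, $K(0)=0$, and $K=1+O(e^{4\mu})$ as $\mu\to-\infty$. The Prandtl--Meyer angle is $\omega(\mu)=\int_0^\mu\sqrt{-K}$ for $\mu\ge0$, and we set $\omega=0$ for $\mu\le0$. It is bounded, because $M=O((\qv-q)^{-1/2})$. We write
\[
w=\theta+\omega,\qquad z=\theta-\omega,\qquad \zeta=\mu+i\theta .
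\]
In the supersonic region $w$ and $z$ are the Riemann invariants.

We use the entropies given by Chaplygin's separated solutions, as in \cite{M85,M95,CSW}.

\begin{lemma}\label{chap}
For $\re\xi>-3/2$ the system
\begin{equation}\label{XY}
X'=\xi Y,\qquad Y'=\xi KX
\end{equation}
has a solution with $e^{-\xi\mu}(X,Y)\to(1,1)$ as $\mu\to-\infty$, such that
\[
\m(\xi,\mu)=(m_1,m_2):=e^{-\xi\mu}(X,i\rho Y)
\]
is holomorphic in $\xi$ and jointly continuous up to $\mu=-\infty$ and $\mu=\mu_*$, and
\begin{equation}\label{mb}
|\m|\le Ce^{C_1|\xi|},\qquad m_2(\xi,\mu_*)=-i\xi\,m_1(\xi,\mu_*).
\end{equation}
The field $Q_\xi(q,\theta)=e^{\xi\zeta}(m_1u^\perp+m_2u)$ satisfies, for $0<q<\qv$,
\begin{equation}\label{dQ}
dQ_\xi=A\,du^\perp+B\,d(\rho u),\qquad B_q=f'A_\theta,
\end{equation}
where $A=e^{i\xi\theta}(X+\xi\rho Y)$ and $B=ie^{i\xi\theta}(Y+\xi X/\rho)$.
\end{lemma}

\begin{proof}
For $\mu\le0$, define $m_1=e^{-\xi\mu}X$ and $e^{-\xi\mu}Y$ by the expression
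\[
1+\frac\xi2\int_{-\infty}^\mu\big(1\mp e^{-2\xi(\mu-t)}\big)(K(t)-1)\,m_1(t)\,dt,
\]
with the upper and the lower sign respectively. The kernel is bounded by $C|\xi|e^t$. Hence the Volterra series converges, is holomorphic in $\xi$, and is bounded by $e^{C|\xi|}$.

For $\mu\ge0$, $|K|$ increases, so $E=|X|^2+|Y|^2/(1+|K|)$ satisfies $E'\le2|\xi|(1+|K|)^{1/2}E$. As $\omega$ is bounded, $|X|\le Ce^{C|\xi|}$. By \eqref{K}, $|K|\le(1/\rho)'$, and so $\rho|Y|\le|Y(0)|+|\xi|\sup|X|$. Since $dX/dq=\xi\rho Y/q$, the function $X$ has a limit at $\mu_*$. L'H\^opital's rule gives $\rho Y\to-\xi X(\mu_*)$. Joint continuity follows from Cauchy's estimates in $\xi$.

Finally, \eqref{dQ} follows from \eqref{K}, \eqref{XY} and the relations $\partial_\theta u=u^\perp$, $\partial_\mu u=u/\rho$, $\partial_\mu(\rho u)=\rho^2Ku$.
\end{proof}

For $\xi\ge0$ we have $|Q_\xi|\le C_\xi q$, and we set $Q_\xi=0$ at $q=0$. Clearly $Q_0=u^\perp+i\rho u$. For $\xi=1$, the pair $X=(p(0)-p)/q$, $Y=q-X/\rho$ solves \eqref{XY}, where $p(0)$ is the stagnation pressure. Its Wronskian with the solution of Lemma \ref{chap} is constant and tends to $0$ as $q\to0$. Therefore, up to a positive factor,
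\begin{equation}\label{Q1}
Q_1=e^{i\theta}\big[(p(0)-p)\,e^\perp+i(\rho q^2+p-p(0))\,e\big].
\end{equation}
Up to sign, its real and imaginary parts are the rows of $\rho u\otimes u+(p-p(0))I$.

\begin{lemma}[Compactness]\label{cc}
Let $U$ be a disc and let $(q_k,\theta_k):U\to[0,\qv]\times\R$ be measurable. Suppose that for each rational $\xi\ge0$ there are uniformly bounded fields $\mathcal Q_k$ such that $\mathcal Q_k-Q_\xi(q_k,\theta_k)\to0$ in $L^2(U)$ and $\{\dv\mathcal Q_k\}$ is precompact in $H^{-1}_{loc}(U)$. Then a subsequence of $q_ke(\theta_k)$ converges a.e.
\end{lemma}

The proof is in the Appendix. For a smooth function $\phi$ of two variables and $u=\nabla\phi$, put $\phi_{nn}=\nabla^2\phi(e^\perp,e^\perp)$ where $u\ne0$, and $\phi_{nn}=0$ elsewhere. Let $\Arg u\in(-\pi,\pi]$ be the principal angle.

\begin{lemma}[Turning of level lines]\label{turn}
Let $\phi$ be smooth near a closed disc $\overline U$, and suppose that on the closure of every subdomain its minimum is attained on the boundary. Let $\varphi\in C_c^\infty(U)$ be radial about the centre of $U$ and nonincreasing. Then for $0<\kappa<1$,
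\[
\int\varphi\,\phi_{nn}\le-\int(\Arg u)\,u^\perp\cdot\nabla\varphi
+\frac C\kappa\|\nabla\varphi\|_\infty\int_{E}q,\qquad E=U\cap\{u_1\le\kappa q\},
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
For a regular value $t$, orient $\Sigma_t=U\cap\{\phi=t\}$ by $e^\perp$. Its tangent turns at the rate $\phi_{nn}/q$. Let $U_r$ be the concentric disc of radius $r$, and let $\Theta(t,r)$ be the total turning of $\Sigma_t\cap U_r$. By Sard's theorem and the coarea formula,
\[
\int\varphi\,\phi_{nn}=\iint\Theta(t,r)\,|\varphi'(r)|\,dr\,dt .
\]
For a.e.\ $r$, $\Sigma_t$ is transversal to $\partial U_r$, and $\Sigma_t\cap\overline{U_r}$ consists of finitely many simple arcs and closed curves. On a closed curve $\nabla\phi$ points inwards, by the hypothesis on minima. Such a curve contributes $-2\pi$ and may be dropped.

Consider an arc from $a$ to $b$. We use Hopf's secant argument \cite{Ho}. The direction of the secant is a continuous function on the triangle of ordered pairs of points of the arc. So the turning of the tangent equals the turning of the secants issuing from $a$ plus that of the secants ending at $b$. Each of these two families stays in an open half-plane. The turning of the arc is therefore
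\[
\angle\big(e^\perp(a),b-a\big)+\angle\big(b-a,e^\perp(b)\big),\qquad \angle\in(-\pi,\pi).
\]
This differs from $\Arg u(b)-\Arg u(a)$ by at most $4\pi$. The two are equal if $e^\perp(a)$, $e^\perp(b)$ and $b-a$ all have positive second component.

If this last condition fails, then either $a\in E$, or $b\in E$, or $\int\cos\theta\,ds\le0$ along the arc. In the third case $E$ occupies at least the fraction $\kappa/2$ of the arc. Let $E_t^*$ be the union of $E\cap\Sigma_t$ and all subarcs of $\Sigma_t$ with this density property. The Hardy--Littlewood inequality on each component gives $\mathcal H^1(E_t^*)\le C\kappa^{-1}\mathcal H^1(E\cap\Sigma_t)$. We have shown that
\[
\Theta(t,r)\le\sum_{\Sigma_t\cap\partial U_r}(\Arg u)\operatorname{sgn}(e^\perp\cdot n)+4\pi\,\#(E_t^*\cap\partial U_r).
\]
Multiply by $|\varphi'(r)|$ and integrate in $r$ and $t$. Since $\int\#(E_t^*\cap\partial U_r)\,dr\le\mathcal H^1(E_t^*)$, the coarea formula gives the claim.
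\end{proof}

We now formulate the approximate problem. After a dilation, $\mathcal O\subset B_{1/2}$. Take a smooth axisymmetric function $d\ge0$ which vanishes exactly on $\mathcal O$ and equals $1$ outside $B_{3/4}$, and regular values $t_k\downarrow0$ of $d$. Let $D_k$ be the intersection of $B_k$ with the unbounded component of $\{d>t_k\}$. These smooth connected domains exhaust $\Omega$. Let $D$ be one of them. Its boundary consists of a sphere $\partial B_L$ and a wall $\Gamma\subset B_1$. The next lemma is the strong maximum principle together with Hopf's lemma, for strong solutions; see \cite[Chapters 3 and 9]{GT}.

\begin{lemma}[Minimum principle]\label{mp}
Let $g\in W^{2,s}(D)$, $s>N$, with $\partial_ng=0$ on $\Gamma$. Suppose that $g$ has a local minimum at $\x_0\in D\cup\Gamma$, and that $a^{ij}\partial_{ij}g\le C|\nabla g|$ near $\x_0$ with bounded, uniformly elliptic coefficients. Then $g$ is constant near $\x_0$. For $\x_0\in D$ the condition on $\Gamma$ is not needed.
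\end{lemma}

Fix $q_\infty<q_1<q_2<\qc$. Fix a smooth function $S$ with $S=0$ on $[0,q_1]$, $0<S'\le1$ on $(q_1,\infty)$, and $S'=1$ on $[q_2,\infty)$. Define
\[
\bar\rho(q)=\exp\Big(-\int_0^{\min(q,q_2)}(1-S')M^2\,\frac{dq}q\Big),\qquad
\ba(u)=\bar\rho(q)u,\qquad T=\rho/\bar\rho .
\]
Then $\bar\rho=\rho$ on $[0,q_1]$, and $\bar\rho$ is constant on $[q_2,\infty)$. The symmetric matrix $(\ba^{ij})=D\ba$ is bounded and uniformly positive definite. Also $T'=-S'TM^2/q$, so $T$ decreases strictly from $1$ to $0$ on $[q_1,\qv]$. Let $\hat q(\tau)$ be its inverse, extended by $q_1$ for $\tau\ge1$ and by $\qv$ for $\tau\le0$.

We normalize $f(q_1)=0$. Since $df=-\rho^{\gamma-3}q^{-2}d\rho$ and $\gamma<2$, we have $f\le C\rho^{\gamma-2}$ for $q\ge q_1$. Hence
\begin{equation}\label{Tf}
|T'|(1+f)\le CS',\qquad T(1+f)\le C\qquad\text{on }[q_1,\qv).
\end{equation}
This is the only place where $\gamma<2$ is used.

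For $\eps,\delta\in(0,1)$ the approximate problem for $(\phi,\tau)$ is
\begin{equation}\label{app}
\left\{\begin{aligned}
&\eps\Dv\ba(\nabla\phi)=R:=S(q)-S(\hat q(\tau))&&\text{in }D,\\
&\Dv\big(\tau\ba(\nabla\phi)\big)=\delta\Dv\big(\bar\rho(q)\nabla\tau\big)&&\text{in }D,\\
&\phi=q_\infty x,\quad\tau=1&&\text{on }\partial B_L,\\
&\partial_n\phi=\partial_n\tau=0&&\text{on }\Gamma,
\end{aligned}\right.
\end{equation}
where $u=\nabla\phi$ and $q=|u|$. The approximate density is $\tau\bar\rho$. With $\sigma=\tau e^{-\phi/\delta}$, the second equation says that
\begin{equation}\label{J}
\Dv\mathbf J=0,\qquad \mathbf J:=\tau\ba-\delta\bar\rho\nabla\tau=-\delta\bar\rho\,e^{\phi/\delta}\nabla\sigma .
\end{equation}
The first equation implies the inequality on which all our comparisons rest:
\begin{equation}\label{key}
\Dv\ba(\nabla\phi)=\ba^{ij}(u)\,\partial_{ij}\phi\le\eps^{-1}(q-q_1)_+ .
\end{equation}
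In particular, $\phi-u_0\cdot\x$ satisfies the differential inequality of Lemma \ref{mp} for every constant vector $u_0$ with $|u_0|\le q_1$.

\section{Proof of Theorem \ref{thm1}}\label{s3}

\subsection{Uniform upper bound estimate}

\begin{lemma}\label{ex}
Problem \eqref{app} has an axisymmetric solution in $W^{2,s}(D)$ for all $s<\infty$. The functions $\phi$, $\tau$ and $\hat q=\hat q(\tau)$ are smooth in $D$, and
\begin{equation}\label{basic}
0<\tau\le1,\qquad|\phi|\le q_\infty L,\qquad|\delta\log\sigma|\le q_\infty L,\qquad\int_{\partial B_L}\ba\cdot n\ge0 .
\end{equation}
For some $\alpha>0$, $\|\phi\|_{C^{1,\alpha}(\overline D)}$ is bounded independently of $\delta$.
\end{lemma}

\begin{proof}
Let $\Lambda\ge S(\qv)$, and let $g\in C(\overline D)$ be axisymmetric with $|g|\le\Lambda$. The monotone equation $\eps\Dv\ba(\nabla\phi)=g$, with the boundary conditions in \eqref{app}, has a unique solution. It is bounded in $C^{1,\alpha}(\overline D)$ by \cite{Li}, and then in $W^{2,s}(D)$ by linear theory. Next solve the linear equation \eqref{J} for $\sigma$, with $\sigma=e^{-q_\infty x/\delta}$ on $\partial B_L$ and $\partial_n\sigma=0$ on $\Gamma$. The maximum principle gives $\sigma>0$ and $|\delta\log\sigma|\le q_\infty L$. Put $\tau=\sigma e^{\phi/\delta}$. The map
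\[
g\mapsto\min(S(q),\Lambda)-S(\hat q(\tau))
\]
is continuous and compact and preserves the set of admissible $g$. By Schauder's theorem it has a fixed point, and \eqref{key} holds there.

At the fixed point,
\begin{equation}\label{tau}
\delta\Dv(\bar\rho\nabla\tau)-\ba\cdot\nabla\tau=\tau g/\eps .
\end{equation}
Since $g\ge0$ where $\tau>1$, Lemma \ref{mp} applied to $-\tau$ gives $\tau\le1$. Thus $\phi\le-\delta\log\sigma\le q_\infty L$. Lemma \ref{mp} and \eqref{key} give $\phi\ge-q_\infty L$. As $|g|\le q+\qv$, the estimates of \cite{Li} for bounded solutions now bound $\phi$ in $C^{1,\alpha}(\overline D)$ independently of $\Lambda$ and $\delta$. For large $\Lambda$ we therefore have $g=R$.

We have $-R\le S(\hat q)\le C(1-\tau)$, because $S'\le C|T'|$ near $q_1$. By \eqref{tau} and the strong maximum principle, either $\tau\equiv1$ or $\tau<1$ in $D$. In both cases interior Schauder estimates give the smoothness. Finally, $\int_{\partial B_L}\mathbf J\cdot n=0$ and $\partial_n\tau\ge0$ on $\partial B_L$. This gives the last inequality in \eqref{basic}.
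\end{proof}

Let $D'=\{\x\in D:\dist(\x,\partial D)>\sqrt\eps\}$ and $v=\phi-q_\infty x$.

\begin{theorem}[$L^\infty$ estimates]\label{unif}
There are constants $C_0,s_0$, independent of $D,\eps,\delta$, such that for $L\ge s_0$ and $\eps\le\eps_0(L)$,
\begin{gather}
q\le C_0\quad\text{in }D',\label{qb}\\
-C_0s^{-1/2}\le\min_{|\x|=s}v\le C_0\quad\text{for }s_0\le s\le L.\label{vb}
\end{gather}
\end{theorem}

\begin{proof}
\emph{Step 1: the speed.} Let $\x_0\in D'$, $r=|\x-\x_0|$ and $r_0=4N\eps$. In this step balls are centred at $\x_0$. Take the control function
\[
h(r)=12\qv\eps\big(e^{(r-r_0)/(4\eps)}-1\big),\qquad r_0\le r\le\sqrt\eps .
\]
At an interior maximum of $\phi-h$ in this annulus we would have $q=h'\ge3\qv$, and hence
\[
\tfrac23h'\le q-\qv\le R=\eps\bar\rho\Delta\phi\le\eps\Big(h''+\frac{N-1}rh'\Big)\le\tfrac12h',
\]
which is absurd. For small $\eps$ we have $h(\sqrt\eps)>2q_\infty L$. So \eqref{basic} gives $\phi\le\sup_{B_{r_0}}\phi+h$ in the annulus.

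Thus $g=\eps^{-1}(\sup_{B_{4r_0}}\phi-\phi)$ is nonnegative in $B_{4r_0}$, and $\inf_{B_{r_0}}g\le C$. In the variable $(\x-\x_0)/\eps$ it satisfies $|\Dv\ba(\nabla g)|\le|\nabla g|+\qv$. Harnack's inequality bounds $g$ on $B_{2r_0}$, and the interior gradient estimate gives \eqref{qb}.

\emph{Step 2: $\min_{\partial B_1}v\le0$.} Suppose not. By \eqref{key}, the strong minimum principle and Hopf's lemma, $v>0$ for $1\le|\x|<L$ and $\partial_nv<0$ on $\partial B_L$. On that sphere $\nabla v=(\partial_nv)n$. The monotonicity of $\ba$ gives $(\ba(u)-\ba(u_\infty))\cdot n<0$ there. This contradicts the last inequality in \eqref{basic}.

\emph{Step 3: a control function which is constant near the body.} Let $M_\infty=M(q_\infty)$ and
\[
r=\Big(\frac{x^2}{1-M_\infty^2}+y^2\Big)^{1/2}.
\]
Choose $r_1$ with $\overline{B_1}\subset\{r<r_1\}$, and let $\eta>0$ be small. For $r_2$ large there is a smooth function $a(r)\in[0,q_\infty]$ with
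\[
a=0\ \ (r\le r_1),\qquad a=q_\infty\ \ (r\ge r_2),\qquad|ra'|+|r^2a''|\le\eta^2 .
\]
Take a smooth $b(r)<0$ such that $b'=\eta$ for $r\le r_2$, $-\frac32\le rb''/b'\le0$ everywhere, and $b=-Cr^{-1/2}$ for large $r$. Then $0<b'\le\eta$. Put
\[
\chi_0=a(r)x+b(r).
\]
We have $|\nabla\chi_0|\le q_\infty+C\eta<q_1$. We claim that $\Dv\ba(\nabla\chi_0)>0$ for $\x\ne0$.

The function $r$ is convex and $\Delta r\ge c/r$. So for $r\le r_2$,
\[
\Dv\ba(\nabla\chi_0)\ge(c\eta-C\eta^2)/r .
\]
For $r\ge r_2$ we use $D\ba(u_\infty)=\rho(q_\infty)\operatorname{diag}(1-M_\infty^2,1,\dots,1)$ and $N\ge3$:
\[
\Dv\ba(\nabla\chi_0)\ge\rho(q_\infty)\Big(b''+\frac{N-1}rb'\Big)-C\eta\frac{b'}r
\ge\Big(\frac{\rho(q_\infty)}2-C\eta\Big)\frac{b'}r .
\]
The claim follows for small $\eta$. By \eqref{key}, $\phi-\chi_0$ has no local minimum in $D\setminus\{0\}$.

Let $\chi=\chi_0$ for $r\ge r_1$ and $\chi=b(r_1)$ for $r\le r_1$, so that $\chi\ge\chi_0$. Let $s_0=r_2\le s\le L$, and consider the minimum of $\phi-\chi$ over $\overline D\cap\overline{B_s}$. It is not attained at a point of $B_s$ with $r\ge r_1$, since $\phi-\chi_0$ would have a local minimum there. By Lemma \ref{mp}, the set of minimum points with $r<r_1$ is then open and closed in $\overline D$, and hence empty. So the minimum is attained on $\partial B_s$, where $\phi-\chi=v-b$.

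For $s=L$ this gives $\phi\ge\chi$ in $D$, which is the lower bound in \eqref{vb}. For general $s$ it gives, with Step 2,
\[
\min_{\partial B_s}v\le\min_{\partial B_s}(\phi-\chi)\le\min_{\partial B_1}(\phi-\chi)\le C.\qedhere
\]
\end{proof}

\subsection{Lower bound estimate of density and the flow angle}

The entropy $Q_\xi$ is not $2\pi$-periodic in $\theta$ unless $\xi$ is an integer. We therefore need a single-valued angle.

\begin{lemma}\label{low}
For fixed $D$ and $\eps$, $\tau$ has a positive lower bound independent of $\delta$, and $\delta\nabla\log\tau\to0$ uniformly on $D'$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Here the potential itself is the control function. By \eqref{app}, $g=\log\tau+\lambda\phi$ satisfies
\[
\delta\Dv(\bar\rho\nabla g)+\mathbf b\cdot\nabla g=(1+\lambda\delta)\big(R/\eps-\lambda\bar\rho q^2\big)
\]
with a bounded field $\mathbf b$. Since $R\le S(q)\le C\bar\rho q^2$, the right side is nonpositive for $\lambda=C/\eps$. Lemma \ref{mp} gives $\log\tau\ge-2\lambda q_\infty L$.

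Suppose that $\delta|\nabla\tau(\x_\delta)|\ge c>0$ along a sequence $\delta\to0$, with $\x_\delta\in D'$. By \eqref{tau}, $\tilde\tau(\x)=\tau(\x_\delta+\delta\x)$ solves
\[
\Dv(\bar\rho\nabla\tilde\tau)-\ba\cdot\nabla\tilde\tau=O(\delta).
\]
By Lemma \ref{ex} the coefficients are uniformly H\"older continuous, and along a subsequence they tend to constants. So a subsequence of $\tilde\tau$ converges in $C^1_{loc}(\R^N)$ to a bounded nonconstant solution of $\Delta\tilde\tau=\mathbf b_0\cdot\nabla\tilde\tau$, with $\mathbf b_0$ constant. The Fourier transform of a bounded solution is supported at the origin, so the solution is constant. This is a contradiction.
\end{proof}

\begin{lemma}\label{crit}
The function $\sigma$ has no critical point in $D$ off the axis.
\end{lemma}

\begin{proof}
Regard $\sigma$ as a function on the closed meridian section of $D$. By Lemma \ref{mp}, every component of $\{\sigma>t\}$ or of $\{\sigma<t\}$ meets the outer semicircle. There $\sigma$ is strictly monotone. So both sets are connected, and hence path connected.

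In the open meridian section, which is connected, $\sigma$ is a nonconstant solution of $\Delta\sigma+\mathbf b\cdot\nabla\sigma=0$ with smooth $\mathbf b$. By the Hartman--Wintner theorem \cite{HW}, at a critical point $\x_0$ the function $\sigma-\sigma(\x_0)$ is asymptotic to a nonzero homogeneous harmonic polynomial of degree at least two. Put $t=\sigma(\x_0)$. There are then four short segments issuing from $\x_0$ on which $\sigma-t$ has alternating signs. Joining the two positive segments within $\{\sigma>t\}$, we get a Jordan curve through $\x_0$ that separates the two negative segments. This contradicts the connectedness of $\{\sigma<t\}$.
\end{proof}

We now fix the approximating sequence. For $D=D_k$, choose $\eps_k\to0$ so small that Theorem \ref{unif} applies and
\begin{equation}\label{strip}
k^N|D_k\setminus D_k'|\to0 .
\end{equation}
Then choose $\delta_k$ by Lemma \ref{low} so that
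\begin{equation}\label{tiny}
\delta|\nabla\log\tau|\le\eps e^{-2/\eps}\quad\text{in }D'.
\end{equation}
We usually omit the index $k$.

Let $U\Subset\Omega^+$ be a disc and let $k$ be large. By Lemma \ref{crit}, the field $u-\delta\nabla\log\tau=-\delta\nabla\log\sigma$ does not vanish in $U$. So it has a continuous real-valued angle. Where $q>\eps e^{-2/\eps}$, we let $\theta$ be the angle of $u$ that differs from it by less than $\pi/2$. By \eqref{tiny}, $\theta$ is well defined and smooth on this set. Elsewhere we take any measurable determination of the angle of $u$.

\subsection{$H^{-1}_{loc}$ compactness of the entropy pairs}

Constants may now depend on $U$ and $\xi$, but not on $k$. Put
\[
\bar f(q)=\int_{q_1}^q\frac{dq}{\bar\rho q},\qquad Z^*=Tf-\bar f .
\]
For $q<\qv$ we have $\bar f'=Tf'$ and $(Z^*)'=T'f$. By \eqref{Tf}, $Z^*$ is bounded. We extend $T$ and $Z^*$ by constants to $q\ge\qv$. Again by \eqref{Tf},
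\begin{equation}\label{close}
(q-\qv)_++|T(q)-\tau|+|Z^*(q)-Z^*(\hat q)|\le C|R| .
\end{equation}
The chain rule and \eqref{app} give
\begin{align*}
\Dv\big(\bar f(q)\ba\big)&=\bar f(q)\,R/\eps+e\cdot\nabla q,\\
\Dv\big(Z^*(\hat q)\ba\big)&=-\bar f(\hat q)\,R/\eps+\delta f(\hat q)\Dv(\bar\rho\nabla\tau).
\end{align*}
To justify the first identity across stagnation points, replace $\bar f$ by $\max(\bar f,-j)$ and let $j\to\infty$. Monotone convergence applies because $\bar f\le0$ and $R\le0$ where $q\le q_1$. On $\{u=0\}$ we have $\nabla u=0$ and $R=0$ a.e., and the terms are read as zero.

In the meridian plane $e\cdot\nabla q=\dv u-\phi_{nn}$. Adding the two identities, we obtain
\begin{equation}\label{id}
\dv(\mathbf G-u)+\frac{N-2}yG_2+\phi_{nn}=\mathcal D,
\end{equation}
where
\begin{align*}
\mathbf G&=\big(\bar f(q)+Z^*(\hat q)\big)\ba-\delta f(\hat q)\bar\rho\nabla\tau,\\
\mathcal D&=\eps^{-1}\big(\bar f(q)-\bar f(\hat q)\big)\big(S(q)-S(\hat q)\big)+\delta\bar\rho f'(\hat q)|T'(\hat q)||\nabla\hat q|^2 .
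\end{align*}
Both terms of $\mathcal D$ are nonnegative. By \eqref{qb}, \eqref{Tf} and \eqref{tiny}, $u$ and $\mathbf G$ are uniformly bounded. Lemma \ref{turn} applies to $\phi$, by \eqref{key} and Lemma \ref{mp}. Testing \eqref{id} with a radial cutoff on a slightly larger disc, we find $\int_U\mathcal D\le C$.

Since $S'\le1\le C\bar f'$ on $(0,C_0+\qv]$, we have $\mathcal D\ge cR^2/\eps$. The interior $H^2$ estimate for $\Dv\ba(\nabla\phi)=R/\eps$ then shows that, for every disc $U\Subset\Omega^+$,
\begin{equation}\label{diss}
\int_U\Big(\mathcal D+\frac{R^2}\eps+\eps|\nabla u|^2\Big)\le C .
\end{equation}

Now fix $\xi\ge0$, and let $A,B$ be as in Lemma \ref{chap}. By \eqref{mb} and \eqref{dQ},
\[
|A|+|A_\theta|\le C,\qquad|B_q|\le Cf',\qquad|B|+|B_\theta|\le C(1+f_+).
\]
Define
\[
Z(q,\theta)=\int_{q_1}^qT'B\,dq,\qquad W=TB-Z,\qquad Q^0=Q_\xi-Z\ba .
\]
By \eqref{Tf}, the functions $Z$, $W$ and their $\theta$-derivatives are bounded, and
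\begin{equation}\label{ZW}
|Z_q|+|Z_{q\theta}|\le CS',\qquad|W_q|=|TB_q|\le C\bar f' .
\end{equation}
Since $\rho u=T\ba$, \eqref{dQ} becomes
\begin{equation}\label{dQ0}
dQ^0=A\,du^\perp+W\,d\ba-Z_\theta\,\ba\,d\theta .
\end{equation}
The coefficients are continuous up to $q=\qv$. For $q>\qv$ we freeze $A$, $W$ and $Z$ at their values at $\qv$ and put
\[
Q^0(q,\theta)=Q^0(\qv,\theta)+(1-\qv/q)(Au^\perp+W\ba).
\]
Then $Q^0$ is $C^1$ for $q>0$, and \eqref{dQ0} holds up to an error $O((q-\qv)_+)\,d\theta$.

Write $\hat Z=Z(\hat q,\theta)$, and define $\hat W$, $\hat B$, $\hat Z_\theta$ in the same way. On $\{q\ge e^{-2/\eps}\}$ consider
\[
\mathbf P=Q^0+\hat Z\ba-\delta\hat B\bar\rho\nabla\tau .
\]
By \eqref{Tf} and \eqref{tiny}, the last term is $O(\eps q)$, so $|\mathbf P|\le Cq$. From \eqref{dQ0}, \eqref{close} and $\dv u^\perp=0$ we get
\begin{align*}
\dv\mathbf P={}&(W-\hat W)\dv\ba+(\hat Z_\theta-Z_\theta)\,\ba\cdot\nabla\theta\\
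&+\hat B\dv\mathbf J-\delta\bar\rho\nabla\hat B\cdot\nabla\tau+O(|R||\nabla u|).
\end{align*}
We estimate the four terms in turn. Since $\dv\ba=R/\eps+O(1)$, \eqref{ZW} bounds the first by $C(\mathcal D+1)$. Since $q|\nabla\theta|\le|\nabla u|$, it bounds the second by $C|R||\nabla u|$. The third is bounded, because $\dv\mathbf J=-(N-2)J_2/y$, $|\mathbf J|\le C\tau$ and $\tau|\hat B|\le C$. In the fourth, the part containing $B_q$ is at most $C\mathcal D$. The part containing $B_\theta$ is at most $C\eps|\nabla u|$, by \eqref{tiny}.

Finally, put
\[
\mathcal Q=\beta(q)\mathbf P,\qquad\beta(q)=\min\{1,(2+\eps\log q)_+\}.
\]
The cutoff vanishes for $q\le e^{-2/\eps}$, equals $1$ for $q\ge e^{-1/\eps}$, and satisfies $|q\beta'|\le\eps$. Therefore
\begin{gather*}
|\dv\mathcal Q|\le C\big(1+\mathcal D+(|R|+\eps)|\nabla u|\big),\\
\big|\mathcal Q-Q_\xi(\min(q,\qv),\theta)\big|\le C(|R|+\eps).
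\end{gather*}
By \eqref{diss}, $\dv\mathcal Q$ is bounded in $L^1(U)$, and hence precompact in $W^{-1,s}(U)$ for $1<s<2$. It is also bounded in $W^{-1,\infty}(U)$. By Murat's lemma \cite{Mu}, it is precompact in $H^{-1}_{loc}(U)$. Thus $(\min(q,\qv),\theta)$ satisfies the hypotheses of Lemma \ref{cc}.

\subsection{Entropy solution}

By Theorem \ref{unif}, a subsequence of $\phi_k$ converges locally uniformly in $\Omega$ to an axisymmetric function $\phi$ satisfying \eqref{control}. From now on $u=\nabla\phi$ denotes the limit velocity. Cover $\Omega^+$ by countably many discs and use Lemma \ref{cc}, \eqref{close} and \eqref{diss}. The axis is a null set, so along a further subsequence
\[
u_k\to u,\qquad\mathbf J_k\to\rho u,\qquad\mathbf G_k\to f\rho u\qquad\text{a.e.\ in }\Omega,
\]
and $|u|\le\qv$. The $L^1$ bound on $\dv\mathcal Q$ for $\xi=1$, together with \eqref{Q1}, proves the assertion about $\dv(\rho u\otimes u+pI)$. It remains to check Definition \ref{def}.

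(i) For large $k$ we have $\int_{D_k}\mathbf J_k\cdot\nabla\Phi=0$. Recall that $\mathbf J=\tau\bar\rho\nabla(-\delta\log\sigma)$ and $\tau\bar\rho\le1$. Test \eqref{J} with $\varphi^2\delta\log\sigma$, where $\varphi\in C_c^\infty(B_k)$, $\varphi=1$ on $B_{k/2}$ and $|\nabla\varphi|\le4/k$. By \eqref{basic} this gives
\[
\int_{D_k\cap B_{k/2}}|\mathbf J_k|^2\le Ck^N .
\]
By \eqref{strip}, the contribution of $D_k\setminus D_k'$ to $\int\mathbf J_k\cdot\nabla\Phi$ tends to zero. On $D_k'$ the fields $\mathbf J_k$ are uniformly bounded, and dominated convergence gives (i).

(ii) Let $u$ take its values in such a sector on a disc $U\Subset\Omega^+$. Lemma \ref{turn} may be applied in rotated coordinates, so we may take the sector to be $|\theta|\le\alpha<\pi/2$. Put $\kappa=\frac12\cos\alpha$. On the set $E$ of that lemma for $\phi_k$ we have $|u_k|\le C|u_k-u|$. Hence
\[
\limsup_{k\to\infty}\int\varphi\,(\phi_k)_{nn}\le-\int\theta u^\perp\cdot\nabla\varphi .
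\]
By \eqref{id} and $\mathcal D\ge0$, the left side of \eqref{ent} is nonnegative on every radial nonincreasing test function with small support. Its mollifications are therefore nonnegative, which proves \eqref{ent}.

(iii) Let $u^\pm$ be the traces at a jump point $\x_0$, with normal $n$ pointing to the $+$ side. The blow-up of $u$ at $\x_0$ is the corresponding step function, and it solves \eqref{mer} without the source. So $u^\pm$ have the same tangential component and the same normal mass flux $j$. Orient $n$ so that $j>0$. Then $u^\pm$ lie in a sector of opening less than $\pi$.

Take $r_i\to0$, and rescale $\phi_{k_i}$ and $\mathbf G_{k_i}$ about $\x_0$ at scale $r_i$, with $k_i\to\infty$ sufficiently fast. The rescaled gradients and fields converge in $L^1_{loc}$ to the blow-ups of $u$ and $f\rho u$, and the source in \eqref{id} acquires a factor $r_i$. The argument for (ii) shows that the jump of $Q^*\cdot n$ is nonnegative, where $Q^*=\theta u^\perp+f\rho u-u$.

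We have $dQ^*=\theta\,du^\perp+f\,d(\rho u)$. Integrating by parts along the segment from $u^-$ to $u^+$, we obtain
\[
0\le[Q^*\cdot n]=-\int_{u^-}^{u^+}(\rho u\cdot n-j)\,df .
\]
The derivative of $\rho u\cdot n$ with respect to $u\cdot n>0$ is $\rho\big(1-(u\cdot n)^2\rho^{1-\gamma}\big)$. It changes sign once, from positive to negative. Thus $\rho u\cdot n>j$ inside the segment. It follows that $f$ decreases from $u^-$ to $u^+$, that is, $\rho^+>\rho^-$. This proves Theorem \ref{thm1}. \qed

\section{Proof of Theorem \ref{thm2}}\label{s4}

Fix $\kappa>0$ and put $\ell=1+\frac1{2N}$. In this section $u_0\in\R^N$ is a constant vector with $|u_0|\le q_1-\kappa$, and $v=\phi-u_0\cdot\x$. Constants are uniform in $u_0$. Axial symmetry is not used. The idea of extracting regularity from comparisons with a restricted class of test functions appears in Savin's work \cite{Sa}. Here comparison is available from one side only, and conservation of mass replaces the other side.

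\subsection{Gradient estimate}

\begin{lemma}\label{wh}
If $\overline{B_{2r}}\subset\Omega$, then
\begin{equation}\label{wh1}
\Big(\fint_{B_r}|\nabla v|^\ell\Big)^{1/\ell}\le\frac Cr\Big(\inf_{B_r}v-\inf_{B_{2r}}v\Big).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to prove this for $\phi_k$ with $k$ large. We use only \eqref{qb} and the fact that $\Dv\ba(\nabla\phi_k)\le0$ where $|\nabla\phi_k|\le q_1$. Both are invariant under rescaling, so let $r=1$.

For $0<t\le\kappa$, let $E$ be the open set $B_1\cap\{|\nabla v|>t\}$, and suppose it is nonempty. Choose $g\in C_c^\infty(E)$ with $0\le g\le1$ and $\int g\ge|E|/2$. The control function is the solution of
\[
\Dv\ba(u_0+\nabla\chi)=-c_0t|E|^{-\frac1{N+1}}g\ \text{ in }B_2,\qquad\chi=0\ \text{ on }\partial B_2 .
\]
The right side has $L^{N+1}$ norm at most $c_0t$. For a small fixed $c_0$, the inverse function theorem gives a solution with $\|\chi\|_{W^{2,N+1}}\le Cc_0t$, and hence with $|\nabla\chi|\le t/2$. It is smooth in $B_2$.

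Suppose that $v-\chi$ attains its minimum over $\overline{B_2}$ at an interior point. Near that point $|\nabla v|<t$. There $g=0$ and $|\nabla\phi_k|<q_1$, so
\[
\Dv\big(\ba(u_0+\nabla v)-\ba(u_0+\nabla\chi)\big)\le0 .
\]
By the strong minimum principle, $v-\chi$ is constant near that point. Consequently the minimum is also attained on $\partial B_2$, and $v\ge\inf_{B_2}v+\chi$.

The equation for $\chi$ is a linear equation in divergence form, with the symmetric uniformly elliptic matrix $\int_0^1D\ba(u_0+s\nabla\chi)\,ds$. Its Green function in $B_2$ is bounded below on $B_1\times B_1$ by a positive constant depending only on the ellipticity \cite{LSW}. Hence $\chi\ge ct|E|^{N/(N+1)}$ in $B_1$, and
\[
t\,\big|B_1\cap\{|\nabla v|>t\}\big|^{\frac N{N+1}}\le C\Big(\inf_{B_1}v-\inf_{B_2}v\Big).
\]
Because $|\nabla v|\le C_0+q_1$, this holds for all $t>0$ with a larger constant. Since $\ell<(N+1)/N$, it implies \eqref{wh1}.
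\end{proof}

Apply Poincar\'e's inequality and \eqref{wh1} on the balls $B_{2^{-i}r}(\x)$, $i\ge0$. The right sides telescope, and we get
\begin{equation}\label{wh2}
\fint_{B_r(\x)}v-v(\x)\le C\Big(v(\x)-\inf_{B_{2r}(\x)}v\Big).
\end{equation}
Let $v_-=\max(-v,0)$ and $\vartheta=C/(1+C)<1$. For concentric balls $B_t\subset B_{t'}\Subset\Omega$, \eqref{wh2} implies
\[
\sup_{B_t}v_-\le\vartheta\sup_{B_{t'}}v_-+C(t'-t)^{-N}\int_{B_{t'}}|v| .
\]
Iterating along radii whose increments decrease with a ratio $\lambda<1$ such that $\vartheta\lambda^{-N}<1$, we obtain $\sup_{B_{2r}}v_-\le C\fint_{B_{4r}}|v|$. We may subtract from $v$ its mean over $B_{4r}$. Then \eqref{wh1} and Poincar\'e's inequality give
\begin{equation}\label{rh}
\Big(\fint_{B_r}|u-u_0|^\ell\Big)^{1/\ell}\le C\fint_{B_{4r}}|u-u_0|\qquad\text{if }\overline{B_{4r}}\subset\Omega .
\end{equation}

\subsection{Regularity}

\begin{lemma}\label{reg}
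There is $\eta>0$ with the following property. If $|u_*|\le q_1-2\kappa$, $\overline{B_{2r}}\subset\Omega$ and $\fint_{B_{2r}}|u-u_*|\le\eta$, then $u$ is smooth in $B_r$ and
\[
\sup_{B_r}|u-u_*|\le C\fint_{B_{2r}}|u-u_*| .
\]
\end{lemma}

\begin{proof}
For a ball $B_s\Subset\Omega$, let $u_0$ be the mean of $u$ over $B_s$ and let $E(s)=\fint_{B_s}|u-u_0|$. Suppose $|u_0|\le q_1-\kappa$. Since $\rho u=\ba(u)$ for $q\le q_1$, the equation reads
\[
\Dv\big(D\ba(u_0)\nabla v\big)=\Dv\mathbf F,\qquad|\mathbf F|\le C|\nabla v|^2 .
\]
Fix $1<\ell_0<\ell$. As $\nabla v$ is bounded, \eqref{rh} gives $\fint_{B_{s/4}}|\mathbf F|^{\ell_0}\le CE(s)^\ell$. By the Calder\'on--Zygmund inequality, on $B_{s/4}$ the function $v$ is the sum of a solution of the homogeneous constant coefficient equation and a function whose gradient has mean modulus at most $CE(s)^{\ell/\ell_0}$. Thus, for $0<\lambda<1/8$,
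\[
E(\lambda s)\le C\lambda E(s)+C\lambda^{-N}E(s)^{\ell/\ell_0}.
\]
With $\lambda$ fixed and small, this gives $E(\lambda s)\le E(s)/2$ whenever $E(s)$ is small.

Start with any ball of radius $r$ centred in $B_r$, and iterate. The successive means differ from $u_*$ by at most $C\fint_{B_{2r}}|u-u_*|$, so they remain admissible if $\eta$ is small. Campanato's criterion gives H\"older continuity and the stated bound. Schauder theory gives smoothness.
\end{proof}

This proves the first assertion of Theorem \ref{thm2}.

\subsection{Far field}

Take $u_0=u_*=u_\infty$ and $\kappa=(q_1-q_\infty)/2$. By \eqref{control}, $V=v+C$ is nonnegative outside $B_{s_0}$, and each sphere $\partial B_s$ contains a point where $V\le2C$. For large $|\x|$ and $r\le|\x|/4$, \eqref{wh2} gives $\fint_{B_r(\x)}V\le CV(\x)$. So every ball of comparable radius inside $B_r(\x)$ contains a point where $V\le CV(\x)$. A chain of boundedly many such balls shows that $\inf_{B_{|\x|/4}(\x)}V\le C$ for all large $|\x|$. By \eqref{wh1},
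\[
\fint_{B_{|\x|/4}(\x)}|u-u_\infty|\le C/|\x| .
\]
By Lemma \ref{reg}, $u$ is smooth outside a ball and $|\nabla v|\le C/|\x|$ there. In particular the flow is subsonic for large $|\x|$, and $v$ is bounded.

The rest is classical; compare \cite{FG}. Near infinity, $v$ is a bounded solution of a linear uniformly elliptic equation in divergence form. So it has a limit $v_\infty$ \cite{Mo}. The fundamental solution of such an equation is comparable to $|\x|^{2-N}$ \cite{LSW}, and the maximum principle gives $v-v_\infty=O(|\x|^{2-N})$. Interior estimates give $\nabla^jv=O(|\x|^{2-N-j})$ for $j=1,2$.

Let $\tilde v\in C^\infty(\R^N)$ agree with $v-v_\infty$ near infinity, and put $g=\ba^{ij}(u_\infty)\partial_{ij}\tilde v$. Then $g=O(|\nabla v||\nabla^2v|)=O(|\x|^{1-2N})$, so $|\x|g$ is integrable for $N\ge3$. By Definition \ref{def}(i) the mass flux through large spheres vanishes, and hence $\int g=0$. Representing $\tilde v$ as the Newtonian potential of $g$ for this constant coefficient operator, we obtain \eqref{decay}. This proves Theorem \ref{thm2}. \qed

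\section{Appendix}

\begin{proof}[Proof of Lemma \ref{cc}]
For a measure $\nu$ write $\av{g}=\int g\,d\nu$. We say that a family of complex fields \emph{commutes} for $\nu$ if
\begin{equation}\label{com}
\av{P\times P'}=\av P\times\av{P'}
\end{equation}
for all $P,P'$ in the real span of their real and imaginary parts.

Pass to a subsequence such that, for every integer $n\ge1$, the pair $(q_k,\theta_k\bmod2\pi n)$ generates a Young measure. Apply the div-curl lemma \cite{Ta}. At a.e.\ point of $U$ we obtain probability measures $\nu_n$ on $[0,\qv]\times(\R/2\pi n\mathbb Z)$ for which the fields $Q_\xi$, $0\le\xi\in\frac1n\mathbb Z$, commute. They all have the same image $\bar\nu$ under $(q,\theta)\mapsto u$. We must show that $\bar\nu$ is a Dirac mass, and we may assume $\bar\nu\ne\delta_0$.

\smallskip
\emph{Step 1: a positive combination.} Put $\mathcal J(Q)=\im Q\times\re Q$. Then $\mathcal J(Hu^\perp+Gu)=q^2\im(G\bar H)$. Put $\mathsf j(\xi,\mu)=\im(m_2\bar m_1)$.

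For real $\lambda$ and $\xi=-i\lambda$, \eqref{XY} shows that $\re(X\bar Y)$ is constant, and hence equal to $1$. So $\mathsf j(-i\lambda,\mu)=\rho$. If $\lambda\ne0$, it also follows that $\re X$ and $\im X$ are independent solutions of
\begin{equation}\label{h}
h''=-\lambda^2Kh .
\end{equation}
The solution with $h(0)=1$ and $h'(0)=0$ is at least $1$ on $[0,\mu_*)$. Therefore $m_1(-i\lambda,\mu_*)\ne0$. This is also true for $\lambda=0$. By \eqref{mb}, $\mathsf j(\xi,\mu_*)=-(\re\xi)|m_1|^2$.

Given $\Lambda\ge0$, we can thus find a small rational $\kappa>0$ such that $\mathsf j(\kappa-i\lambda,\mu_*)<0$ for $|\lambda|\le\Lambda$. By continuity there are $b,c>0$ such that
\begin{equation}\label{pos}
b\,\mathsf j(-i\lambda,\mu)-e^{2\kappa\mu}\mathsf j(\kappa-i\lambda,\mu)\ge c\qquad(|\lambda|\le\Lambda,\ \mu\le\mu_*).
\end{equation}

\smallskip
\emph{Step 2: passage to real angles.} Use \eqref{pos} with $\Lambda=0$. By uniform continuity there is $\xi_0\in(0,1)$ such that
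\[
b\mathcal J(Q_\xi)-\mathcal J(Q_{\xi+\kappa})\ge cq^4\qquad(0\le\xi\le\xi_0).
\]
Let $n$ run through the multiples of the denominator of $\kappa$. By \eqref{com} and $\bar\nu\ne\delta_0$,
\[
\frac1n\sum_{\xi\in\frac1n\mathbb Z\cap[0,\xi_0+\kappa]}\Big|\int Q_\xi\,d\nu_n\Big|^2\ge c>0 .
\]
On bounded intervals of $[0,\infty)$, the function $\xi\mapsto e^{\xi\mu}\m(\xi,\mu)$ is bounded and of bounded variation, uniformly in $\mu$. Expanding the square and summing by parts, we get
\[
\iint\frac{qq'\,d\nu_n\,d\nu_n}{1+\dist(\theta-\theta',2\pi n\mathbb Z)}\ge c .
\]
Hence the integral of $q\,d\nu_n$ over some $\theta$-interval is at least $c$, with $c$ and the length of the interval independent of $n$.

A translation of $\theta$ by a multiple of $2\pi$ preserves $u$ and multiplies $Q_\xi$ by a constant. So we may assume that these intervals stay bounded. Regard $\nu_n$ as a measure on $[0,\qv]\times[-\pi n,\pi n)$. Take a vague limit along a subsequence, and let $\nu$ be its restriction to $(0,\qv]\times\R$. Then $\nu\ne0$, and its mass is at most one.

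Let $I\subset[0,\infty)$ be a bounded interval. The sums $\frac1n\sum_{\xi\in I\cap\frac1n\mathbb Z}Q_\xi$ converge locally uniformly to $\int_IQ_\xi\,d\xi$. By summation by parts they are bounded by $C/(1+|\theta|)$ for $|\theta|\le\pi n$. So these integrals commute for $\nu$. Dividing by $|I|$ and shrinking $I$, we conclude that all $Q_\xi$, $\xi\ge0$, commute for $\nu$.

It suffices to prove that $\nu$ is a Dirac mass of mass one. Indeed, $\nu_n$ then converges to it narrowly, and so $\bar\nu$ is a Dirac mass.

\smallskip
\emph{Step 3: an integral representation.} We use P\'olya's representation of functions of exponential type \cite{Bo}, in a half-plane. Let $C_2=C_1+1$, and let $\mathcal C$ be the positively oriented boundary of the half-strip $\{\re\eta<C_2,\ |\im\eta|<C_2\}$. For $\eta\in\mathcal C$ put
\[
\mathbf k(\eta,\mu)=\frac1{2\pi i}\int\m(\xi,\mu)e^{-\xi\eta}\,d\xi .
\]
The integral is taken along the ray from $-1$ in the direction $i$, $1$ or $-i$, according as $\eta$ lies on the lower, right or upper side of $\mathcal C$. By \eqref{mb}, $|\mathbf k|\le Ce^{\re\eta}$. Moreover,
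\begin{equation}\label{polya}
\m(\xi',\mu)=\int_{\mathcal C}\mathbf k(\eta,\mu)e^{\xi'\eta}\,d\eta\qquad(\re\xi'>-1).
\end{equation}
To see this for nonreal $\xi'$, integrate first in $\eta$. The right side becomes the sum of the integrals of
\[
\frac{\m(\xi,\mu)\,e^{(\xi'-\xi)C_2(1\mp i)}}{2\pi i\,(\xi-\xi')}
\]
over the positively oriented boundaries of the quadrants $\{\re\xi>-1,\ \pm\im\xi>0\}$. Each integrand decays exponentially in its quadrant, and Cauchy's formula gives \eqref{polya}. The case of real $\xi'$ follows by continuity.

Let $C_3=\mu_*+C_2$. Let $\mathfrak A$ be the Banach algebra of functions $F(\zeta)=\int_{[0,\infty)}e^{\xi\zeta}d\varsigma(\xi)$, where $\varsigma$ is a complex measure with $\int e^{C_3\xi}d|\varsigma|<\infty$. By Fubini's theorem the fields $Q[F]=\int Q_\xi\,d\varsigma$ commute for $\nu$, and
\begin{equation}\label{QF}
Q[F]=Hu^\perp+Gu,\qquad(H,G)=\int_{\mathcal C}\mathbf k(\eta,\mu)F(\zeta+\eta)\,d\eta .
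\end{equation}

\smallskip
\emph{Step 4: exponential moments.} For integers $l$ with $2^l>2C_3$ put
\[
\psi_l(\zeta)=\frac1l\sum_{j=l+1}^{2l}\frac{\zeta}{1-2^{-j}\zeta}.
\]
Since $\zeta/(1-\zeta/s)=s^2\int_0^\infty e^{\xi(\zeta-s)}d\xi-s$, we have $\psi_l\in\mathfrak A$. Also $\psi_l(\zeta)\to\zeta$ pointwise. For $\re\zeta\le C_3$,
\begin{equation}\label{psi}
|\psi_l'|\le4,\qquad|\im\psi_l'|+|\psi_l''|\le C/l,\qquad|\im\psi_l|\le4|\im\zeta| .
\end{equation}
For the bound on $\im\psi_l'$, note that $|\im(1-t)^{-2}|\le C\min(|t|,|t|^{-2})$ when $\re t\le\frac12$, and sum over $t=2^{-j}\zeta$. For the last bound, use $\im\frac{\zeta}{1-\zeta/s}=\im\zeta/|1-\zeta/s|^2$.

Fix $\lambda\in\R$ and put $F_l=e^{-i\lambda\psi_l}\in\mathfrak A$. Put also $\lambda_l(\zeta)=\lambda\re\psi_l'(\zeta)$, so that $|\lambda_l|\le4|\lambda|$. By \eqref{psi}, for large $l$ and $\eta\in\mathcal C$,
\[
\Big|\frac{F_l(\zeta+\eta)}{F_l(\zeta)}\Big|\le Ce^{|\eta|/2},\qquad
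\frac{F_l(\zeta+\eta)}{F_l(\zeta)}-e^{-i\lambda_l(\zeta)\eta}\to0 .
\]
Both statements are uniform in $\re\zeta\le\mu_*$, and the convergence is locally uniform in $\eta$. By \eqref{polya} and \eqref{QF}, for each fixed $\kappa\ge0$ the coefficients $(H,G)$ of $Q[e^{\kappa\zeta}F_l]$ equal
\[
e^{\kappa\zeta}F_l(\zeta)\big(\m(\kappa-i\lambda_l(\zeta),\mu)+o(1)\big),
\]
with $o(1)$ uniform in $\zeta$. Take $\kappa$ and $b$ from \eqref{pos} with $\Lambda=4|\lambda|$, and let $V_l$ be the bounded function $q|F_l|$. For large $l$,
\[
b\mathcal J(Q[F_l])-\mathcal J(Q[e^{\kappa\zeta}F_l])\ge cV_l^2,\qquad|Q[F_l]|+|Q[e^{\kappa\zeta}F_l]|\le CV_l .
\]
So \eqref{com} gives $\av{V_l^2}\le C\av{V_l}^2$. Since $V_l\le qe^{4|\lambda\theta|}$, for every $t>0$ we have
\[
\av{V_l}\le Ce^{4|\lambda|t}+\nu(|\theta|>t)^{1/2}\av{V_l^2}^{1/2}.
\]
For large $t$ the last term can be absorbed, so $\av{V_l^2}$ is bounded in $l$. By Fatou's lemma,
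\begin{equation}\label{mom}
\av{q^2e^{2\lambda\theta}}<\infty\qquad\text{for every }\lambda\in\R .
\end{equation}
Dominated convergence now gives $Q[F_l]\to Q_{-i\lambda}$ in $L^2(\nu)$. We have $Q_{-i\lambda}=e^{\lambda\theta}(Xu^\perp-\lambda^{-1}X'\rho u)$. By Step 1, all the fields
\begin{equation}\label{P}
e^{\lambda\theta}\big(hu^\perp-\lambda^{-1}h'\rho u\big),\qquad\lambda\in\R\setminus\{0\},\quad h\text{ a real solution of \eqref{h}},
\end{equation}
therefore commute for $\nu$. They extend continuously to $q=\qv$. The use of such exponential entropies goes back to DiPerna \cite{Di}, and to Morawetz \cite{M85} for transonic flow.

\smallskip
\emph{Step 5: large $\lambda$.} For $\lambda\ge1$ let $h_\lambda$ solve \eqref{h} with $h_\lambda(0)=1$ and $h_\lambda'(0)=0$. Let $\tilde h_\lambda$ be the solution which equals $h_\lambda(\mu)\int_\mu^{\mu_*}h_\lambda^{-2}$ for $\mu\ge0$. Then
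\[
h_\lambda'\tilde h_\lambda-h_\lambda\tilde h_\lambda'=1 .
\]
Let $P_{\pm\lambda}$ and $\tilde P_{\pm\lambda}$ be the fields \eqref{P} with exponent $\pm\lambda$, formed with $h_\lambda$ and $\tilde h_\lambda$ respectively.

On $(0,\mu_*)$ the function $g_\lambda=h_\lambda'/(\lambda h_\lambda)$ solves
\[
g_\lambda'=\lambda(\omega'^2-g_\lambda^2),\qquad g_\lambda(0)=0 .
\]
As $\omega'$ is strictly increasing, $0<g_\lambda<\omega'$ and $g_\lambda$ is increasing. By \eqref{K}, $\rho g_\lambda\le\lambda$, and $\rho g_\lambda\to\lambda$ as $\mu\to\mu_*$. For $0<t<\mu$, integration over $[t,\mu]$ gives
\[
g_\lambda(\mu)^2\ge\omega'(t)^2-\frac{\omega'(\mu)}{\lambda(\mu-t)} .
\]
So $g_\lambda\to\omega'$ as $\lambda\to\infty$, pointwise and in $L^1(0,\mu_*)$. Hence $h_\lambda=e^{\lambda\omega+o(\lambda)}$ uniformly on $[0,\mu_*]$. On this interval $\tilde h_\lambda$ is convex, nonnegative and zero at $\mu_*$, so it decreases. Its definition and the Wronskian give $\tilde h_\lambda+|\tilde h_\lambda'|\le C/h_\lambda$.

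For $\mu\le0$, both solutions satisfy $|h|+|h'|/\lambda\le C\lambda^{1/2}$. Indeed, this quantity is bounded on $[-1/\lambda,0]$. For $\mu\le-1/\lambda$ we use that $h^2+h'^2/(\lambda^2K)$ is nondecreasing in $\mu$, that $K\le1$, and that $K(-1/\lambda)\ge c/\lambda$. Altogether, uniformly in $(q,\theta)$,
\begin{equation}\label{up}
|P_{\pm\lambda}|\le qe^{\pm\lambda\theta+\lambda\omega+o(\lambda)},\qquad
|\tilde P_{\pm\lambda}|\le qe^{\pm\lambda\theta-\lambda\omega+o(\lambda)} .
\end{equation}

We have $\tilde P_{\pm\lambda}\times P_{\pm\lambda}=\pm\lambda^{-1}\rho q^2e^{\pm2\lambda\theta}$. Define
\[
\mathcal N^\pm_\lambda=\pm\big(P_{\pm(\lambda-1)}\times P_{\pm(\lambda+1)}+\lambda^3\tilde P_{\pm\lambda}\times P_{\pm\lambda}\big).
\]
We claim that $\mathcal N^\pm_\lambda\ge0$ for large $\lambda$, and that at every point with $q>0$,
\begin{equation}\label{lo}
\liminf_{\lambda\to\infty}\frac{\log\mathcal N^+_\lambda}{2\lambda}\ge w,\qquad
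\liminf_{\lambda\to\infty}\frac{\log\mathcal N^-_\lambda}{2\lambda}\ge-z .
\end{equation}
Since $\mathcal N^-_\lambda(q,\theta)=\mathcal N^+_\lambda(q,-\theta)$, we consider only $\mathcal N_\lambda^+$. For $\mu\le0$ its first term is $O(\lambda q^2e^{2\lambda\theta})$, and the second term dominates. For $\mu>0$ the first term equals
\[
q^2e^{2\lambda\theta}h_{\lambda-1}h_{\lambda+1}\,\rho\Delta,\qquad\Delta=g_{\lambda+1}-g_{\lambda-1}.
\]
At $\mu_*$ we have $\rho\Delta=2$. On $(0,\mu_*)$,
\[
\Delta'=\frac2{\lambda-1}g_{\lambda-1}'-(\lambda+1)(g_{\lambda+1}+g_{\lambda-1})\Delta,\qquad\Delta(0)=0 .
\]
Hence $\Delta>0$, and for $0<t<\mu$,
\[
\Delta(\mu)\ge\frac2{\lambda-1}e^{-2(\lambda+1)(\omega(\mu)-\omega(t))}\big(g_{\lambda-1}(\mu)-g_{\lambda-1}(t)\big).
\]
The last factor tends to $\omega'(\mu)-\omega'(t)>0$. Letting $\lambda\to\infty$ and then $t\uparrow\mu$, we obtain \eqref{lo}.

\smallskip
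\emph{Step 6: $\nu$ is carried by a ray.} With respect to $\nu$, let
\[
w_+=\operatorname{ess\,sup}w,\qquad z_-=\operatorname{ess\,inf}z,\qquad\omega_+=\operatorname{ess\,sup}\omega .
\]
At this point $w_+=\infty$ and $z_-=-\infty$ are allowed. By \eqref{lo} and Fatou's lemma,
\[
\liminf_{\lambda\to\infty}\frac{\log\av{\mathcal N_\lambda^+}}{2\lambda}\ge w_+,\qquad
\liminf_{\lambda\to\infty}\frac{\log\av{\mathcal N_\lambda^-}}{2\lambda}\ge-z_- .
\]
By \eqref{com} and Pl\"ucker's identity in $\R^2$, any four fields of the form \eqref{P} satisfy
\[
\av{P^1\times P^2}\av{P^3\times P^4}=\av{P^1\times P^3}\av{P^2\times P^4}-\av{P^1\times P^4}\av{P^2\times P^3}.
\]
Let $(P^1,P^2)$ run over the two pairs in $\mathcal N_\lambda^+$, and $(P^3,P^4)$ over the two pairs in $\mathcal N_\lambda^-$. In each mixed product the exponentials in $\theta$ cancel, up to a factor $e^{2|\theta|}$. So \eqref{up} and \eqref{mom} give
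\[
\av{\mathcal N_\lambda^+}\av{\mathcal N_\lambda^-}\le e^{4\lambda\omega_++o(\lambda)} .
\]
Thus $w_+-z_-\le2\omega_+$. The reverse inequality holds because $w-z=2\omega$. We may therefore define the finite number
\[
\theta_0=w_+-\omega_+=z_-+\omega_+ .
\]

Next take only $(P^3,P^4)=(\tilde P_{-\lambda},P_{-\lambda})$. Each product on the right of Pl\"ucker's identity contains one factor with $\tilde P_{-\lambda}$, and that factor is at most $e^{o(\lambda)}$. Hence
\[
\av{\mathcal N_\lambda^+}\av{\rho q^2e^{-2\lambda\theta}}\le e^{2\lambda\omega_++o(\lambda)} .
\]
It follows that $\theta\ge w_+-\omega_+=\theta_0$ $\nu$-a.e.\ on $\{\rho>0\}$. Exchanging the signs gives $\theta\le z_-+\omega_+=\theta_0$ there. If $\nu(\rho=0)>0$, then $\omega=\omega_+$ on that set, and there
\[
\theta=w-\omega_+\le\theta_0\le z+\omega_+=\theta\qquad\nu\text{-a.e.}
\]
Thus $\theta=\theta_0$ $\nu$-a.e.

\smallskip
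\emph{Step 7: conclusion.} On the ray $\theta=\theta_0$, by \eqref{Q1}, the real span of the real and imaginary parts of $Q_0$ and $Q_1$ contains the fields $qe^\perp(\theta_0)$ and $g(q)e(\theta_0)$, where
\[
g(q)=\rho q(q-\qc)+p-p(0).
\]
We have $g(0)=0$ and $g'=(q-\qc)(\rho q)'$, so $g$ is strictly decreasing on $[0,\qv]$. Complete $\nu$ to a probability measure by placing the missing mass at $q=0$. Then \eqref{com} reads $\av{qg}=\av q\av g$, that is,
\[
\iint(q-q')\big(g(q)-g(q')\big)\,d\nu\,d\nu=0 .
\]
So $q$ is constant a.e.\ for the completed measure. Since the original $\nu$ is nonzero, no mass was added, and $\nu$ is a Dirac mass of mass one.
\end{proof}

\end{document}
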